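\documentclass[12pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newcommand{\newreptheorem}[2]{%
\newenvironment{rep#1}[1]{%
 \def\rep@title{#2 \ref{##1}}%
 \begin{rep@theorem}}%
 {\end{rep@theorem}}}
\makeatother

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{problem}[proposition]{Problem}
\newtheorem{question}[proposition]{Question}
\newreptheorem{theorem}{Theorem}

\newcommand{\bdry}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}

\begin{document}
\title[Pulling apart 2-spheres is undecidable]{Pulling apart 2-spheres in simply connected 4-manifolds is undecidable}
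\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Work of Kobayashi, Matsumoto and Yamasaki from the 1970s determines when two or three homotopy classes of 2-spheres in a simply connected 4-manifold have disjoint representatives. Schneiderman and Teichner built an obstruction theory for any number of spheres, but a general criterion has been lacking. We prove that no computable criterion exists, even for one fixed compact simply connected smooth 4-manifold. The proof uses relative Whitney disks to move the problem into the 3-sphere, where it encodes Hilbert's tenth problem. As a second application, no algorithm computes the number of crossing changes needed to make a link homotopically trivial.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $X$ be a compact simply connected smooth 4-manifold. Classes $\alpha_0,\dots,\alpha_n$ in $H_2(X)\cong\pi_2(X)$ can be \emph{pulled apart} if they are represented by maps $S^2\to X$ with pairwise disjoint images. Each sphere may intersect itself. Disjointness survives small perturbations, so it makes no difference whether the maps are continuous or smooth. For middle dimensional spheres in a simply connected manifold of dimension at least six, the Whitney trick shows that the intersection numbers $\alpha_i\cdot\alpha_j$ are the only obstruction. The failure of that trick in dimension four leaves a basic problem.

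\begin{problem}\label{prob:main}
Determine when classes in a simply connected 4-manifold can be pulled apart.
\end{problem}

For two classes the intersection number is still the only obstruction \cite{Kobayashi}. For three there is a secondary obstruction due to Matsumoto \cite{Matsumoto}, and Yamasaki proved that there is no other \cite{Yamasaki}. Schneiderman and Teichner \cite{ST} treat any number of classes by means of non-repeating Whitney towers, and they solve the problem in several families of cases. In general their invariants depend on the choice of a tower. They observe that for four spheres this dependence already leads to quadratic Diophantine equations. See also \cite{KN}.

Our main result is that Problem~\ref{prob:main} contains every Diophantine problem. Recall that a subset of $\Z$ is \emph{recursively enumerable} if some algorithm lists its elements.

\begin{theorem}\label{thm:main}
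Let $\RR\subseteq\Z$ be recursively enumerable. There are a smooth 4-manifold $X$, obtained from $B^4$ by attaching finitely many 2-handles, and classes $\beta,\gamma,\alpha_1,\dots,\alpha_n\in H_2(X)$ such that $\beta+t\gamma,\alpha_1,\dots,\alpha_n$ can be pulled apart if and only if $t\in\RR$. The intersection form of $X$ is zero.
\end{theorem}

Some recursively enumerable sets are not decidable, and so we obtain the following.

\begin{corollary}\label{cor:main}
There are a compact simply connected smooth 4-manifold $X$ and an integer $n$ such that no algorithm decides which $(n+1)$-tuples of classes in $H_2(X)$ can be pulled apart.
\end{corollary}

Thus no extension of the intersection number and Matsumoto's invariant can be both complete and decidable. The theorem is sharp, in that only recursively enumerable sets can occur in it (Corollary~\ref{cor:re}). Unlike Markov's theorem on the homeomorphism problem, it makes no use of a group with unsolvable word problem.

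The geometric idea comes from the work of Davis on knots in homology spheres \cite{Davis}, which builds on the relative Whitney trick of Davis, Orson and Park \cite{DOP}. There, finger moves arrange that the fundamental group of the exterior of a surface is carried by the boundary of the 4-manifold. Arcs in the exterior can then be pushed to the boundary across disks for which there is no framing obstruction. We apply this to the boundary of the 0-handle of $X$. It turns disjoint spheres in $X$ into a homotopically trivial link in $S^3$ (Proposition~\ref{prop:fusion}), whose Milnor invariants we can compute.

The other ingredient is Matiyasevich's solution of Hilbert's tenth problem \cite{Matiyasevich}. Encoding Diophantine equations by commutators goes back to Roman'kov's work on nilpotent groups \cite{Romankov}, and Whitehead products are used for the same purpose in \cite{CKMVW}.

Our methods also answer a question about classical links. For a link $L$ in $S^3$, let $n_h(L)$ be the least number of crossing changes that make $L$ homotopically trivial. Let $n_d(L)$ be the least number of intersection points between distinct disks, among all collections of immersed disks in $B^4$ bounded by the components of $L$. These numbers agree \cite{DOP}, and they are bounded below by the sum $\Lambda(L)$ of the absolute values of the pairwise linking numbers. They are determined for 3-component links in \cite{DOP} and for 4-component links in \cite{BDMOV}. That program cannot be continued indefinitely.

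\begin{theorem}\label{thm:links}
Let $\RR\subseteq\Z$ be recursively enumerable. There is a computable family of links $L_t\subseteq S^3$, $t\in\Z$, all with the same number of components and the same linking numbers, such that $n_h(L_t)=\Lambda(L_t)$ if and only if $t\in\RR$. In particular, neither $n_h$ nor $n_d$ is computable.
\end{theorem}

For comparison, the unlinking number is known to be NP-hard \cite{dMRST}.

\begin{question}
Our manifolds have nonempty boundary, and our proof needs a large number of spheres. Is Problem~\ref{prob:main} decidable for four spheres? Is it decidable for closed simply connected 4-manifolds?
\end{question}

\subsection*{Outline of paper.}
Section~\ref{sect:fusions} recalls what we need from link homotopy and defines fusions. Section~\ref{sect:relative} uses relative Whitney disks to translate Problem~\ref{prob:main} into a question about fusions. We build the manifold $X$ and prove Theorem~\ref{thm:main} in Section~\ref{sect:main}, and we prove Theorem~\ref{thm:links} in Section~\ref{sect:links}.

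\section{Link homotopy and fusions.}\label{sect:fusions}

Links and surfaces are oriented, and immersions are smooth, proper and generic. We write $[g,h]=ghg^{-1}h^{-1}$. The lower central series of a group $G$ is given by $G_1=G$ and $G_{d+1}=[G,G_d]$.

A link is \emph{homotopically trivial} if it can be turned into the unlink by isotopies and by crossing changes of components with themselves. For a finite set $S$, let $\A(S)$ be the ring of integer polynomials in noncommuting variables $X_a$, $a\in S$, modulo all monomials in which a variable is repeated. Notice that $(1+X_a)^k=1+kX_a$ for all $k\in\Z$. Let $G(S)$ be the multiplicative group generated by the elements $1+X_a$.

\begin{theorem}[\cite{Milnor,Giffen,Goldsmith}]\label{thm:milnor}
Let $K=K_0\cup\dots\cup K_n$ be a link in $S^3$.
\begin{enumerate}
\item $K$ is homotopically trivial if and only if its components bound pairwise disjoint immersed disks in $B^4$.
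\item If $K$ is homotopically trivial, then there is a homomorphism
\[
\mu\colon\pi_1\bigl(S^3\setminus(K_1\cup\dots\cup K_n)\bigr)\to G(\{1,\dots,n\})
\]
which sends a meridian of each $K_a$ to $1+X_a$ and sends the class of $K_0$ to $1$.
\item There is an algorithm which decides whether $K$ is homotopically trivial.
\end{enumerate}
\end{theorem}

In (2), the coefficient of $X_a$ in $\mu(g)$ is the linking number of $g$ with $K_a$.

For a framed link $\LL\subseteq S^3$, let $X(\LL)$ be the result of attaching 2-handles to $B^4$ along $\LL$. The group $H_2(X(\LL))$ is free abelian, with one generator $[L]$ for each component $L$ of $\LL$.

\begin{definition}\label{defn:fusion}
A \emph{colored cable} of $\LL$ is a link $C$ consisting of framed parallel copies of components of $\LL$, each with either orientation and with a color in $\{0,\dots,n\}$. Every color must be used. Let $\alpha_a\in H_2(X(\LL))$ be the signed sum of the copies of color $a$.

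Choose disjoint embedded bands which respect orientations and join the copies of each color in the pattern of a tree. The link $K=K_0\cup\dots\cup K_n$ obtained from $C$ by these band sums is called a \emph{fusion representing} $(\alpha_0,\dots,\alpha_n)$.
\end{definition}

Our link $\LL$ will be assembled from the following pieces. Let $\kappa(y_1,\dots,y_d)$ be an iterated commutator in which each of $d\ge2$ letters appears once, such as $[[y_1,y_2],[y_3,y_4]]$. Start with the Hopf link and leave one component, the \emph{root}, unchanged. Bing double the other repeatedly, following the bracketing of $\kappa$, to get $d$ components called the \emph{leaves}. Call the resulting link $L(\kappa)$. For example, $L([y_1,y_2])$ is the Borromean rings. Let $\pi$ be the group of $L(\kappa)$. For suitable orientations and suitable meridians $y_1,\dots,y_d$ of the leaves, these links have two standard properties \cite{Milnor,Cochran}.
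\begin{itemize}
\item[(L1)] The leaves form an unlink whose group is freely generated by $y_1,\dots,y_d$. In this group the root represents $\kappa$.
\item[(L2)] Modulo $\pi_{d+1}$, the longitude of each component is an iterated commutator in which a meridian of each of the other $d$ components appears once. For the root this commutator is $\kappa$.
\end{itemize}

\section{Relative Whitney disks for planar surfaces}\label{sect:relative}

The finger moves in \cite[Lemma 4.1]{Davis} may create intersections between different components of a surface, which we cannot allow. In the 4-ball they can be avoided by using Milnor's group in the manner of Freedman and Teichner \cite{FT}.

\begin{lemma}[Compare to Lemma 4.1 of \cite{Davis}]\label{lem:onto}
Let $P=P_1\cup\dots\cup P_m$ be a union of compact connected immersed surfaces in $B^4$. Let $Z\subseteq S^3\setminus\bdry P$ be a connected open set containing a meridian of each $P_l$. After finitely many finger moves, each from some $P_l$ to itself, the map $\pi_1(Z)\to\pi_1(B^4\setminus P)$ is surjective. These moves can be made without creating intersections with any other given immersed surface.
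\end{lemma}

\begin{proof}
Choose a meridian $m_l\in\pi_1(Z)$ of each $P_l$. Since $B^4$ is simply connected and each $P_l$ is connected, these elements normally generate the finitely generated group $G=\pi_1(B^4\setminus P)$. Let $\overline G$ be the quotient of $G$ by all relations
\begin{equation}\label{eq:milnor}
[m_l,gm_lg^{-1}]=1,\qquad g\in G,\quad 1\le l\le m.
\end{equation}
Then $\overline G$ is a product of $m$ abelian normal subgroups, so it is nilpotent. It follows that $\overline G$ is generated, and not merely normally generated, by the $m_l$. It also follows that $\overline G$ is finitely presented, so finitely many of the relations \eqref{eq:milnor} imply all of them.

A finger move from $P_l$ to itself along an arc determined by $g$ changes the group of the complement by imposing exactly the relation \eqref{eq:milnor} \cite{Casson}. Finitely many such moves therefore replace $G$ with $\overline G$. By general position the interiors of the guiding arcs miss all of the surfaces involved.
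\end{proof}

A relative Whitney disk has one boundary arc in the boundary of the 4-manifold, and the rest of its boundary runs through a double point of a surface. We use the variant in which the rest of the boundary is a single arc on the surface. Such a disk removes a boundary component instead of a double point.

\begin{proposition}\label{prop:fusion}
Let $\LL$ be a nonempty framed link. Classes $\alpha_0,\dots,\alpha_n\in H_2(X(\LL))$ can be pulled apart if and only if some fusion representing them is homotopically trivial.
\end{proposition}

\begin{proof}
Let $K$ be a homotopically trivial fusion of a colored cable $C$. The components of $C$ bound disjoint parallel copies of the cores of the 2-handles. The bands give disjoint planar cobordisms from $C$ to $K$ in a collar of $\bdry B^4$. The components of $K$ bound disjoint immersed disks in the rest of $B^4$. These pieces fit together to form the required spheres.

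Conversely, take disjoint immersed spheres representing the $\alpha_a$. By an isotopy we make them transverse to the cocores of the 2-handles, with each sphere meeting at least one cocore. After a further isotopy they meet each 2-handle in parallel copies of its core. What remains in $B^4$ is a union of pairwise disjoint connected immersed planar surfaces $P_0,\dots,P_n$. Its boundary is a colored cable $C$ with classes $\alpha_0,\dots,\alpha_n$. We will convert the $P_a$ into disks one band at a time, keeping them disjoint.

Suppose that some bands have been chosen and that $P_a$ still has more than one boundary component. Let $Z$ be the complement in $S^3$ of $C$ and the bands chosen so far, and let $P'=\bigcup_{l\ne a}P_l$. By Lemma~\ref{lem:onto} we may assume that $\pi_1(Z)\to\pi_1(B^4\setminus P')$ is surjective. The surfaces are still pairwise disjoint.

Choose an embedded arc $\sigma\subseteq P_a$ which misses the double points and joins two different boundary components, with its ends on $C$ and away from the bands. By surjectivity, $\sigma$ is homotopic in $B^4\setminus P'$, relative to its ends, to an arc $\tau\subseteq S^3$ with interior in $Z$. By general position $\tau$ is embedded. Thus $\sigma\cup\tau$ bounds an immersed disk $\Delta\subseteq B^4\setminus P'$. We take $\Delta$ to be normal to $P_a$ along $\sigma$ and to meet $S^3$ transversely in $\tau$.

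The normal direction to $\sigma$ in $P_a$ is a nonvanishing section of the normal bundle of $\Delta$ over $\sigma$. Since $\Delta$ deformation retracts to $\sigma$, it extends to a nonvanishing section over $\Delta$. Remove a thin strip about $\sigma$ from $P_a$, and glue in the two pushoffs of $\Delta$ along this section and its negative. The new surface is connected and planar, and it has one fewer boundary component. Its boundary has changed by a band sum along a band with core $\tau$, disjoint from the earlier bands. The disk $\Delta$ may meet itself and $P_a$, but this only produces self-intersections of the new $P_a$.

After finitely many steps we have a fusion of $C$ whose components bound disjoint immersed disks. It is homotopically trivial by Theorem~\ref{thm:milnor}(1).
\end{proof}

We can list all fusions representing a given tuple and test each one using Theorem~\ref{thm:milnor}(3). This gives the converse to Theorem~\ref{thm:main} promised in the introduction.

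\begin{corollary}\label{cor:re}
The set of tuples in $H_2(X(\LL))$ which can be pulled apart is recursively enumerable.
\end{corollary}

\section{Constructing the 4-manifold: The proof of Theorem~\ref{thm:main}.}\label{sect:main}

We need Hilbert's tenth problem in the form of a matrix completion problem. Reductions of this kind appear in \cite{BFS,Shitov}. A proof of the version we use closes this section.

\begin{lemma}\label{lem:matrix}
Let $\RR\subseteq\Z$ be recursively enumerable. There are finite sets $I$ and $J$, a subset $\Omega\subseteq I\times J$, and polynomials $M_{ij}\in\Z[t]$ of degree at most one, for $(i,j)\in\Omega$, with the following property. An integer $t$ lies in $\RR$ if and only if there are vectors $u_i\in\Z^4$, $i\in I$, and $v_j\in\Z^4$, $j\in J$, such that
\begin{equation}\label{eq:system}
u_i\cdot v_j=M_{ij}(t)\qquad\text{for all }(i,j)\in\Omega.
\end{equation}
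\end{lemma}

Fix such data. For each $e\in I\sqcup J$ introduce two colors $e'$ and $e''$, and identify the set of all these colors with $\{1,\dots,n\}$. For $(i,j)\in\Omega$ put $Q_{ij}=\{i',i'',j',j''\}$. Let $\LL$ be the split union of the following links, with every component 0-framed. Some of the leaves are labeled by colors in $\{1,\dots,n\}$.
\begin{itemize}
\item[(A)] Two copies of the Borromean rings, $L([y_1,z_1])$ and $L([y_2,z_2])$, with roots $A_1$ and $A_2$. Their leaves are not labeled.
\item[(B)] For each $(i,j)\in\Omega$, a copy of $L([[y_1,y_2],[y_3,y_4]])$ with root $B_{ij}$ and with leaves labeled $i',i'',j',j''$ in this order.
\item[(C)] For each ordered triple $(a,b,c)$ of distinct colors which is not contained in any $Q_{ij}$, a copy of $L([[y_1,y_2],y_3])$ with leaves labeled $a,b,c$.
\item[(D)] For each ordered quadruple $(a,b,c,d)$ of colors, with repetition allowed, a copy of $L([[[y_1,y_2],y_3],y_4])$ with leaves labeled $a,b,c,d$.
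\end{itemize}
Let $X=X(\LL)$. For $1\le a\le n$ let $\alpha_a$ be the sum of the classes of the leaves labeled $a$. Finally, put
\[
\alpha_0(t)=[A_1]+[A_2]-\sum_{(i,j)\in\Omega}M_{ij}(t)[B_{ij}].
\]

The unknowns in \eqref{eq:system} will record how the spheres run, in canceling pairs, over the four unlabeled leaves. The links of type (B) supply the right hand sides. Those of types (C) and (D) absorb all unwanted terms.

\begin{lemma}\label{lem:yes}
If \eqref{eq:system} has a solution, then some fusion representing $(\alpha_0(t),\alpha_1,\dots,\alpha_n)$ is homotopically trivial.
\end{lemma}

\begin{proof}
Let $F$ be the free group on $x_1,\dots,x_n$, and put $c_e=[x_{e'},x_{e''}]$ for $e\in I\sqcup J$. Name the coordinates of the solution by
\[
u_i=(p_{1i},p_{2i},q_{1i},q_{2i}),\qquad v_j=(q_{1j},q_{2j},-p_{1j},-p_{2j}).
\]
Order $I\sqcup J$ so that $I$ comes first. For $s=1,2$ let $g_s=\prod_e c_e^{p_{se}}$ and $h_s=\prod_e c_e^{q_{se}}$, and set
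\[
w=[g_1,h_1][g_2,h_2]\prod_{(i,j)\in\Omega}[c_i,c_j]^{-M_{ij}(t)}\in F_4.
\]
By a \emph{relator} we mean one of the words $[[x_a,x_b],x_c]$ or $[[[x_a,x_b],x_c],x_d]$ given by the labels on a link of type (C) or (D). Let $R$ be the normal closure of the relators.

We claim that $w\in[F,R]$. The relators of type (D) normally generate $F_4$, so $F_5\subseteq[F,R]$ and we may work modulo $F_5$. There $w$ is a product of powers of the commutators $[c_e,c_f]$ with $e<f$. If $(i,j)\in\Omega$, then the exponent of $[c_i,c_j]$ is
\[
\sum_{s=1}^2(p_{si}q_{sj}-q_{si}p_{sj})-M_{ij}(t)=u_i\cdot v_j-M_{ij}(t)=0.
\]
For any other pair $e<f$, the Jacobi identity gives
\[
[c_e,c_f]\equiv\bigl[[c_e,x_{f'}],x_{f''}\bigr]\,\bigl[[c_e,x_{f''}],x_{f'}\bigr]^{-1}\pmod{F_5}.
\]
Both $[c_e,x_{f'}]$ and $[c_e,x_{f''}]$ are relators of type (C), which proves the claim. Consequently there is an identity
\begin{equation}\label{eq:identity}
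w\cdot\prod_k f_kr_k^{\epsilon_k}f_k^{-1}=1
\end{equation}
in $F$, where the $r_k$ are relators, $\epsilon_k=\pm1$, and the exponents of each relator sum to zero.

Next we construct $K_1,\dots,K_n$. Assign the word $x_a$ to each leaf labeled $a$. Assign $g_s$ and $h_s$ to the leaves of type (A) with meridians $y_s$ and $z_s$. Replace each leaf by one parallel copy for each letter $x_a^{\pm1}$ in its word, with color $a$ and with orientation given by the exponent. All exponent sums in $g_s$ and $h_s$ vanish, so the copies of color $a$ add up to $\alpha_a$.

By (L1) these copies form an unlink $O$. Its group has a basis of meridians in which the meridian of each original leaf is the product of the meridians of its copies, taken in order and with the appropriate exponents. Join the copies of each color by a tree of bands, away from the roots. The resulting link $K_1\cup\dots\cup K_n$ bounds disjoint ribbon disks. The group of their exterior $Y$ is obtained from the group of $O$ by adding one relation $m=fm'f^{-1}$ for each band. Here $m$ and $m'$ are the basis meridians of the copies being joined, and $f$ is determined by the path of the band. We route every band so that $f=1$.

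Now $\pi_1(Y)=F$, and the meridian of each leaf maps to the word assigned to it. By (L1), the root $A_s$ represents $[g_s,h_s]$, the root $B_{ij}$ represents $[c_i,c_j]$, and the remaining roots represent the relators. Take one suitably oriented parallel copy of a root for each factor in \eqref{eq:identity}, including the factors of $w$, and give it color $0$. These copies add up to $\alpha_0(t)$.

The group of the complement of $O$ and its bands surjects onto $F$. We can therefore join the copies of color $0$ by bands in this complement to form a knot $K_0$ which represents the left hand side of \eqref{eq:identity}. Then $K_0$ bounds an immersed disk in $Y$. By Theorem~\ref{thm:milnor}(1), the fusion $K_0\cup\dots\cup K_n$ is homotopically trivial.
\end{proof}

The converse must account for every fusion, with any number of canceling copies of any component of $\LL$ and with arbitrary bands.

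\begin{lemma}\label{lem:no}
If some fusion representing $(\alpha_0(t),\alpha_1,\dots,\alpha_n)$ is homotopically trivial, then \eqref{eq:system} has a solution.
\end{lemma}

\begin{proof}
Let $K$ be such a fusion, obtained from a colored cable $C$. Let $Z$ be the complement in $S^3$ of $C$ and the bands. The map $\pi_1(Z)\to\pi_1(S^3\setminus C)$ is surjective, and its kernel $N$ is normally generated by loops $\delta_b$ encircling the bands $b$.

For each component $c$ of $C$ choose a meridian $m_c$ and a 0-framed pushoff $\ell_c$ in $Z$, joined to the base point by the same path. As a meridian is slid around $c$, it is multiplied by a conjugate of $\delta_b^{\pm1}$ whenever it passes the foot of a band $b$. Hence $[m_c,\ell_c]$ is a product of conjugates of the $\delta_b^{\pm1}$, one for each band attached to $c$. The bands form a forest. Working inward from its extremities, we conclude that
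\begin{equation}\label{eq:bands}
N\text{ is normally generated by the commutators }[m_c,\ell_c].
\end{equation}

Let $E\subseteq S^3\setminus C$ be the exterior of $\LL$. If $c$ is a copy of the component $L$ of $\LL$, then $\ell_c$ is conjugate in $\pi_1(S^3\setminus C)$ to $\lambda_L^{\pm1}$, where $\lambda_L\in\pi_1(E)$ is the longitude of $L$. The sign is given by the orientation of $c$. Choose lifts to $\pi_1(Z)$ of the meridians $y_1,z_1,y_2,z_2$ of the leaves of type (A), and keep the same names for them.

Let $\mu$ be the homomorphism of Theorem~\ref{thm:milnor}(2). For $g\in\pi_1(Z)$ and $e\in I\sqcup J$, write $g(e)$ for the coefficient of $X_{e'}X_{e''}$ in $\mu(g)$. We will show that
\[
u_i=\bigl(y_1(i),y_2(i),z_1(i),z_2(i)\bigr),\qquad
v_j=\bigl(z_1(j),z_2(j),-y_1(j),-y_2(j)\bigr)
\]
solve \eqref{eq:system}.

Fix $(i,j)\in\Omega$. Let $U$ be the group of upper unitriangular $5\times5$ integer matrices. Its lower central subgroup $U_d$ consists of the matrices whose $(k,l)$ entry vanishes for $0<l-k<d$. We have $[U_d,U_{d'}]\subseteq U_{d+d'}$ and $U_5=1$, and the $(1,5)$ entry identifies the central subgroup $U_4$ with $\Z$. Substitute the matrix units
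\[
X_{i'}=E_{12},\qquad X_{i''}=E_{23},\qquad X_{j'}=E_{34},\qquad X_{j''}=E_{45},
\]
and set all other variables to zero. This kills every monomial with a repeated variable, so it turns $\mu$ into a homomorphism $\theta$ with values in $U$. We also write $\theta$ for the induced map on $\pi_1(Z)$. The superdiagonal entries of $\theta(g)$ are the linking numbers of $g$ with the four components $K_a$, $a\in Q_{ij}$. Its $(1,3)$ entry is $g(i)$ and its $(3,5)$ entry is $g(j)$.

Suppose that $\theta(N)\subseteq U_d$. Then $\theta$ induces a homomorphism $\pi_1(S^3\setminus C)\to U/U_d$, which we restrict to $\pi_1(E)$. We claim that every longitude $\lambda_L$ is sent into the image of $U_4$. The linking number of a meridian of $L$ with $K_a$ is the coefficient of $[L]$ in $\alpha_a$. So this meridian is sent into the image of $U_2$ unless $L$ is a leaf with label in $Q_{ij}$. Now apply (L2) to each type of summand.
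\begin{itemize}
\item In type (A) all three meridians land in the image of $U_2$, so the commutator subgroup of the group of the summand lands in the image of $U_4$.
\item In types (B) and (D) the longitudes lie in the fourth lower central subgroup.
\item In type (C) the meridians of the root and of at least one leaf land in the image of $U_2$. Modulo the fourth lower central subgroup, each longitude is a commutator of three of the four meridians, and so it involves one of these two.
\end{itemize}
This proves the claim. If $d\le4$, it follows that $\theta(\ell_c)\in U_d$ for every $c$, and then \eqref{eq:bands} gives $\theta(N)\subseteq U_{d+1}$. Starting from $d=1$, we find that $\theta(N)=1$. Thus $\theta$ is defined on $\pi_1(E)$, and every $\theta(\lambda_L)$ is central.

In the complement of $K_1\cup\dots\cup K_n$, the knot $K_0$ is homotopic to a product of conjugates of the components of $C$ of color $0$. Since $\mu(K_0)=1$ and the images of these components are central,
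\begin{equation}\label{eq:central}
\theta(\lambda_{A_1})\,\theta(\lambda_{A_2})\prod_{(k,l)\in\Omega}\theta(\lambda_{B_{kl}})^{-M_{kl}(t)}=1.
\end{equation}
We evaluate each factor using (L2). The group of a summand of type (A) maps into $U_2$, so its third lower central subgroup maps trivially. Therefore $\theta(\lambda_{A_s})=[\theta(y_s),\theta(z_s)]$, and its $(1,5)$ entry is $y_s(i)z_s(j)-z_s(i)y_s(j)$. If $(k,l)\ne(i,j)$, then some leaf in the summand containing $B_{kl}$ has label outside $Q_{ij}$, and so $\theta(\lambda_{B_{kl}})\in U_5=1$. Finally, a commutator of weight four in $U$ depends only on its arguments modulo $U_2$, so
\[
\theta(\lambda_{B_{ij}})=\bigl[[1+E_{12},1+E_{23}],[1+E_{34},1+E_{45}]\bigr]=1+E_{15}.
\]
The $(1,5)$ entry of \eqref{eq:central} now reads $u_i\cdot v_j-M_{ij}(t)=0$.
\end{proof}

We are ready to assemble the proof of the main theorem, which we restate.

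\begin{reptheorem}{thm:main}
Let $\RR\subseteq\Z$ be recursively enumerable. There are a smooth 4-manifold $X$, obtained from $B^4$ by attaching finitely many 2-handles, and classes $\beta,\gamma,\alpha_1,\dots,\alpha_n\in H_2(X)$ such that $\beta+t\gamma,\alpha_1,\dots,\alpha_n$ can be pulled apart if and only if $t\in\RR$. The intersection form of $X$ is zero.
\end{reptheorem}

\begin{proof}
Take $X$ and the $\alpha_a$ as above. All framings and linking numbers of $\LL$ vanish, so the intersection form is zero. Each $M_{ij}$ has degree at most one, so $\alpha_0(t)=\beta+t\gamma$ for fixed classes $\beta$ and $\gamma$. By Proposition~\ref{prop:fusion} and Lemmas~\ref{lem:yes} and~\ref{lem:no}, the classes $\alpha_0(t),\alpha_1,\dots,\alpha_n$ can be pulled apart if and only if \eqref{eq:system} has a solution. By Lemma~\ref{lem:matrix} this happens if and only if $t\in\RR$.
\end{proof}

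It remains to supply the Diophantine input.

\begin{proof}[Proof of Lemma~\ref{lem:matrix}]
By \cite{Matiyasevich} there is an integer polynomial $P(t,x_1,\dots,x_m)$ such that $t\in\RR$ if and only if $P(t,x_1,\dots,x_m)=0$ has an integer solution. By naming intermediate results with new variables, we replace this equation with a finite system of equations of the forms $x+y=z$, $xy=z$, $x=1$ and $x=t$.

Call the $u_i$ \emph{rows} and the $v_j$ \emph{columns}. For each pair of a row and a column, we may prescribe their product or leave it free. Begin with four rows and four columns whose products are prescribed to form the identity matrix. In any solution these are dual bases of $\Z^4$. After applying an element of $\mathrm{GL}_4(\Z)$ to all rows, and its inverse transpose to all columns, both are the standard basis $e_1,\dots,e_4$. So for any further row or column, we may also prescribe each coordinate or leave it free.

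For each equation in the system add one row and one column, with product prescribed as follows:
\begin{align*}
x+y=z:&\qquad (x,y,z,1)\cdot(1,1,-1,1)=1,\\
xy=z:&\qquad (x,z,0,1)\cdot(y,-1,0,1)=1,\\
x=1:&\qquad (x,0,0,1)\cdot(1,0,0,1)=2,\\
x=t:&\qquad (x,0,0,1)\cdot(1,0,0,1)=t+1.
\end{align*}
Here the numerical coordinates are prescribed, and each occurrence of a variable is a free coordinate. We must force all occurrences of a variable $x$ to agree. This takes three additions for each $x$.

First, add a row $(x,x,x,1)$ and the constant columns $e_1-e_2$ and $e_2-e_3$, and prescribe both products to be zero. This makes the three occurrences of $x$ in that row equal. Do the same with rows and columns exchanged.

Second, add a row $(-1,x,0,1)$ and a column $(x,1,0,1)$ with product $1$. This makes these two occurrences equal.

Third, for $s=1,2,3$ add a column $e_s+\xi e_4$, where $\xi$ is a new free coordinate. Prescribe its product to be zero with every row having an occurrence of $x$ in position $s$. These rows all end in $1$, so this says precisely that all such occurrences equal $-\xi$. Again do the same with rows and columns exchanged.

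The added conditions can be met if and only if all occurrences of each variable agree. Hence the resulting instance of \eqref{eq:system} is solvable if and only if the original system is.
\end{proof}

\section{Intersections of disks and crossing changes}\label{sect:links}

We turn to Theorem~\ref{thm:links}. The passage from disks to crossing changes is due to Davis, Orson and Park. With Lemma~\ref{lem:onto} in hand the argument is short, so we include it.

\begin{proposition}[\cite{DOP}]\label{prop:nd}
For every link $L$ in $S^3$, $n_d(L)=n_h(L)$.
\end{proposition}

\begin{proof}
The trace of a sequence of crossing changes shows that $n_d\le n_h$. Conversely, let $L$ bound immersed disks $D_l$, and let $p\in D_a\cap D_b$ with $a\ne b$. Apply Lemma~\ref{lem:onto} to the disks other than $D_a$. We can then find a relative Whitney disk for $p$ whose interior meets none of those disks. Moving $D_a$ across it by the relative Whitney trick removes $p$, changes one crossing of $L$, and creates only self-intersections of $D_a$. When every such $p$ has been removed, the link is homotopically trivial by Theorem~\ref{thm:milnor}(1).
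\end{proof}

Let $\HH$ be the group of string links up to link homotopy, with strands indexed by a finite set $S$. Let $x_{ab}\in\HH$ be the standard pure braid in which the strands $a$ and $b$ have linking number one, and let $N_{ab}$ be its normal closure. We use the following facts from \cite{Milnor} and \cite{HL}.
\begin{itemize}
\item[(H1)] $N_{ab}$ consists of the elements that become trivial when strand $a$ is deleted and also when strand $b$ is deleted.
\item[(H2)] $N_{ab}$ is isomorphic to the additive group of $\A(S\setminus\{a,b\})$. Write $x_{ab}^f$ for the element corresponding to $f$. Its conjugate by $x_{al}$ is $x_{ab}^{(1+X_l)f}$, and deleting the strand $l\ne a,b$ sets $X_l=0$. The constant term of $f$ is the linking number of the strands $a$ and $b$. The conjugates of $x_{ab}$ in $\HH$ are the $x_{ab}^g$ with $g\in G(S\setminus\{a,b\})$.
\item[(H3)] The closure of $T\in\HH$ is homotopically trivial if and only if $T=1$.
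\end{itemize}

The next observation also underlies \cite{BDMOV}.

\begin{lemma}\label{lem:norm}
If $L$ is the closure of a string link $T$, then $n_h(L)$ is the least number of conjugates of the elements $x_{ab}^{\pm1}$ whose product is $T$ in $\HH$.
\end{lemma}

\begin{proof}
Each conjugate can be undone by one crossing change, and crossing changes of a component with itself can be postponed to the end. This gives one inequality.

For the other, take a disk which cuts $L$ open to give $T$, and carry it along a sequence of isotopies and crossing changes. Each crossing change takes place in a small ball, which we may push off of the disk. By (H3), $n_h(L)$ crossing changes then make $T$ trivial in $\HH$. Suppose that $T'$ and $T''$ differ by one crossing change between distinct strands $a$ and $b$. Up to link homotopy, $(T')^{-1}T''$ is obtained from the trivial string link by pushing a finger of strand $a$ along an arc and through strand $b$. It is therefore a conjugate of $x_{ab}^{\pm1}$.
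\end{proof}

A pair of strands with large linking number will play the role of the summands (C) and (D) of Section~\ref{sect:main}.

\begin{lemma}\label{lem:absorb}
Let $m$ be the rank of $\A(S\setminus\{a,b\})$ as an abelian group. If $f$ has constant term $m$, then $x_{ab}^f$ is a product of $m$ conjugates of $x_{ab}$.
\end{lemma}

\begin{proof}
By (H2) we must write $f$ as a sum of $m$ elements of $G(S\setminus\{a,b\})$. For distinct $l_1,\dots,l_d$ and any $k\in\Z$, the element $(1+X_{l_1})^k(1+X_{l_2})\cdots(1+X_{l_d})$ equals $kX_{l_1}\cdots X_{l_d}$ plus a combination of shorter monomials. Go through the $m-1$ nonconstant monomials from longest to shortest. For each one, subtract from $f$ one element of this form, with $k$ chosen to cancel that monomial. What remains is the constant $1$, which is the last summand.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Regard the data of Lemma~\ref{lem:matrix} as a partially filled matrix. Form the block sum of two copies of it, with every entry of the two off-diagonal blocks prescribed to be zero. For the rest of the proof $I$, $J$, $\Omega$ and $M_{ij}$ refer to this block sum. We claim that $t\in\RR$ if and only if there are vectors
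\begin{equation}\label{eq:ten}
u_i,v_j\in\Z^{10}\text{ with coordinate sum zero and }u_i\cdot v_j=M_{ij}(t)\text{ for all }(i,j)\in\Omega.
\end{equation}
If $t\in\RR$, then there are vectors in $\Z^8$ with the required products. Use the ninth coordinate to correct the sum of each $u_i$ and the tenth to correct the sum of each $v_j$. Conversely, given \eqref{eq:ten}, the integer matrix $(u_i\cdot v_j)$ is block diagonal of rank at most $9$. One of its blocks has rank at most $4$ and so factors through $\Z^4$. Hence $t\in\RR$.

Let $S=\{0,\infty\}\sqcup I\sqcup J$, and let $m$ be as in Lemma~\ref{lem:absorb}. Call a two element subset of $I\sqcup J$ \emph{loose} unless it is $\{i,j\}$ for some $(i,j)\in\Omega$. Let $L_t$ be the closure of a pure braid representing
\[
T_t=x_{0\infty}^{f_t}\prod_{\{a,b\}\text{ loose}}x_{ab}^m,
\qquad\text{where}\quad f_t=10+\sum_{(i,j)\in\Omega}M_{ij}(t)X_iX_j.
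\]
By (H2) such a braid can be computed from $t$. The linking number is $10$ for the pair $\{0,\infty\}$, is $m$ for each loose pair, and is zero otherwise. It remains to show that $n_h(L_t)=\Lambda(L_t)$ if and only if \eqref{eq:ten} can be satisfied.

Suppose that \eqref{eq:ten} holds. For $s=1,\dots,10$ let $u_{is}$ and $v_{js}$ be the $s$'th coordinates, and put
\[
g_s=\prod_{i\in I}(1+u_{is}X_i)\prod_{j\in J}(1+v_{js}X_j).
\]
The difference $f_t-\sum_sg_s$ has no constant or linear terms. For $(i,j)\in\Omega$ it involves neither $X_iX_j$ nor $X_jX_i$. Any three elements of $I\sqcup J$ include a loose pair, so each monomial in the difference contains $X_a$ and $X_b$ for some loose pair $\{a,b\}$. By (H1) and (H2), the corresponding element of $N_{0\infty}$ lies in $N_{ab}$. Since the $N_{ab}$ are normal, we may write
\[
T_t=\prod_{s=1}^{10}x_{0\infty}^{g_s}\prod_{\{a,b\}\text{ loose}}x_{ab}^{f_{ab}}
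\]
for some elements $f_{ab}$. Comparing linking numbers shows that each $f_{ab}$ has constant term $m$. Lemmas~\ref{lem:absorb} and~\ref{lem:norm} now give $n_h(L_t)=\Lambda(L_t)$.

Conversely, suppose that $T_t$ is a product of $\Lambda(L_t)$ conjugates of the $x_{ab}^{\pm1}$. The linking numbers force these to be ten elements $x_{0\infty}^{g_1},\dots,x_{0\infty}^{g_{10}}$ with $g_s\in G(I\sqcup J)$, together with conjugates of $x_{ab}$ for loose pairs $\{a,b\}$. Let $u_{is}$ and $v_{js}$ be the coefficients of $X_i$ and $X_j$ in $g_s$. Deleting all strands except $0$, $\infty$ and one other shows that each of the vectors $u_i$ and $v_j$ has coordinate sum zero.

Now let $(i,j)\in\Omega$, and delete all strands except $0,\infty,i,j$. This kills every factor belonging to a loose pair. Thus $\sum_sg_s$ and $f_t$ agree once all variables other than $X_i$ and $X_j$ are set to zero. If we also let $X_i$ and $X_j$ commute, then $g_s$ becomes $(1+u_{is}X_i)(1+v_{js}X_j)$. Comparing coefficients of $X_iX_j$ gives $u_i\cdot v_j=M_{ij}(t)$, so \eqref{eq:ten} holds.

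Taking $\RR$ to be undecidable shows that $n_h$ is not computable. By Proposition~\ref{prop:nd}, neither is $n_d$.
\end{proof}

\end{document}
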